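\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\lieC}[1]{\mathfrak{#1}_{\CC}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\AV}{\mathcal{AV}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\tM}{\widetilde{M}}
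\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Criteria for finite multiplicities in the branching problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the restriction of an irreducible representation of a real reductive Lie group $G$ to a reductive subgroup $H$ with algebraic Lie algebra has finite multiplicities. Continuous spectrum is allowed. The multiplicities are finite if and only if each point of the associated variety whose projection to $\lieC{h}$ is nilpotent lies in the null cone for the complexified maximal compact subgroup of $H$. The same criterion holds for Harish-Chandra modules, for smooth representations and for direct integral decompositions of unitary representations, so these three notions of finite multiplicity coincide. For linear $G$, we also express the criterion by wave front sets. As an application, all subquotients of a degenerate principal series on $G/Q$ have finite multiplicities exactly when a minimal parabolic subgroup of $H$ has an open orbit on $G/Q$.
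\end{abstract}

\section{Introduction}

Two phenomena can stand in the way of writing down the branching law of an infinite-dimensional representation. The restriction may fail to decompose discretely, and its multiplicities may be infinite. The first stage of T.~Kobayashi's program for the branching problem \cite{Ko15} asks for criteria that decide, for a given representation and a given subgroup, whether they occur. For discrete decomposability, Kobayashi conjectured a criterion in terms of nilpotent orbits, and M.~Kitagawa \cite{Ki26} has recently proved it for linear groups. Here we give the criterion for finite multiplicities. It applies to every irreducible representation, whether or not the restriction is discretely decomposable.

We fix the setting and review what is known. Let $G$ be a connected real reductive Lie group, not necessarily linear, with Cartan involution $\theta$, maximal compact subgroup $K$ and Cartan decomposition $\lie{g}=\lie{k}\oplus\lie{p}$. Let $H$ be a closed connected $\theta$-stable subgroup, and put $K_H=H\cap K$. We assume that $\ad(\lieC{h})$ is an algebraic subalgebra of $\End(\lieC{g})$. This holds, for example, if $H$ is semisimple, symmetric, or the identity component of an algebraic subgroup. We identify $\lie{g}$ with $\lie{g}^*$ by an invariant form and write $\pr\colon\lieC{g}\to\lieC{h}$ for the orthogonal projection. If a group $L$ acts linearly on a finite-dimensional space $E$, its null cone is
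\[
\cN(E,L)=\{X\in E: 0\in\overline{L\cdot X}\}.
\]

Let $V$ be an irreducible $(\lie{g},K)$-module, $V^\infty$ its Casselman--Wallach globalization, $\AV(V)\subset\lieC{p}$ its associated variety and $\WF(V)\subset\lie{g}$ its wave front set. The multiplicity of an irreducible $(\lie{h},K_H)$-module $V'$ can be measured by $\Hom_{\lie{h},K_H}(V,V')$, or by the space $\Hom_H(V^\infty,V'^\infty)$ of continuous symmetry breaking operators. If $V$ comes from a unitary representation $\pi$, there is also the multiplicity function $n_\pi$ in
\begin{equation}\label{eq:integral}
\pi|_H\simeq\int^\oplus_{\widehat H} n_\pi(\sigma)\,\sigma\,d\omega(\sigma).
\end{equation}

When all $V$ are considered at once, finiteness is decided by the following theorem. Let $P_G$ and $P_H$ be minimal parabolic subgroups of $G$ and $H$.

\begin{fact}[Kobayashi--T.~Oshima {\cite[Theorem C]{KO13}}]\label{fact:KO}
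Suppose that $G$ and $H$ are defined algebraically over $\RR$. Then $\Hom_H(V^\infty,V'^\infty)$ is finite dimensional for all $V$ and $V'$ if and only if $P_H$ has an open orbit on $G/P_G$.
\end{fact}

Most pairs $(G,H)$ violate this condition, and then the answer depends on $V$. For an individual $V$, two properties stronger than finiteness have been characterized. The first is $\lie{h}$-admissibility, that is, discrete decomposability with finite multiplicities. The next statement completes the work of Kobayashi \cite{Ko98a,Ko98b,Ko19}.

\begin{fact}[Kitagawa {\cite[Theorem 1.4 and Fact 1.5]{Ki26}}]\label{fact:Ki}
Suppose that $G$ is linear. Then $V|_{\lie{h},K_H}$ is discretely decomposable if and only if $\WF(V)\cap\cN(\lie{h}^\perp,H)=\{0\}$, and $V$ is $\lie{h}$-admissible if and only if $\WF(V)\cap\lie{h}^\perp=\{0\}$.
\end{fact}

The second is uniform boundedness of the multiplicities. Kitagawa \cite[Theorem 1.2]{Ki21} showed that it is equivalent to a coisotropy condition on the complex nilpotent orbit attached to the annihilator of $V$; see also \cite{Ko22}. For finiteness itself, sufficient conditions are given in \cite{Ya94,AG21,Ko22}, but we know of no earlier necessary and sufficient condition. Our main result provides one.

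\begin{theorem}\label{thm:main}
For an irreducible $(\lie{g},K)$-module $V$, the conditions \textup{(1)--(4)} below are equivalent.
\begin{enumerate}[label=\upshape(\arabic*)]
\item $\dim\Hom_H(V^\infty,V'^\infty)<\infty$ for every irreducible $(\lie{h},K_H)$-module $V'$.
\item $\dim\Hom_{\lie{h},K_H}(V,V')<\infty$ for every irreducible $(\lie{h},K_H)$-module $V'$.
\item Every $K_H$-isotypic component of $V$ is finitely generated over the center of $\cU(\lieC{h})$.
\item Every $X\in\AV(V)$ such that $\pr(X)$ is nilpotent belongs to $\cN(\lieC{p},K_{H,\CC})$.
\end{enumerate}
If $V$ comes from a unitary representation $\pi$, they are also equivalent to
\begin{enumerate}[label=\upshape(\arabic*),start=5]
\item $n_\pi(\sigma)<\infty$ for $\omega$-almost every $\sigma$ in \eqref{eq:integral}.
\end{enumerate}
\end{theorem}

In particular, finiteness depends only on $\AV(V)$, and it passes to every module with a smaller associated variety. Finiteness almost everywhere in the direct integral forces finiteness for every $V'$, unitary or not. When the multiplicities are finite, they are bounded on the set of $V'$ containing a given $K_H$-type (Proposition \ref{prop:easy}). We do not claim that the three multiplicities are equal. For compact $H$, condition (4) reduces to the known criterion for $K_H$-admissibility; see \cite{Ko19}.

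The criterion also has a form parallel to Fact \ref{fact:Ki}.

\begin{theorem}\label{thm:WF}
If $G$ is linear, the conditions of Theorem \ref{thm:main} are equivalent to
\begin{enumerate}[label=\upshape(\arabic*),start=6]
\item Every $X\in\WF(V)$ such that $\pr(X)$ is nilpotent belongs to $\cN(\lie{g},H)$.
\end{enumerate}
\end{theorem}

\begin{example}
Unlike boundedness, finiteness is not determined by the annihilator. Let $G=\mathrm{SL}(2,\RR)^3$ and let $H$ be the diagonal. Let $D^+$ and $D^-$ be the two discrete series of $\mathrm{SL}(2,\RR)$ with a given infinitesimal character, and write $\AV(D^\pm)=\CC X_\pm$. Then $D^+\boxtimes D^+\boxtimes D^+$ satisfies (4). The module $D^+\boxtimes D^+\boxtimes D^-$ has the same annihilator, and (4) fails at $(X_+,-X_+,X_-)$.
\end{example}

As an application, we extend Fact \ref{fact:KO} from $G/P_G$ to all real flag varieties. The analogue for bounded multiplicities and complex flag varieties is \cite[Example 1.7]{Ko22}.

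\begin{corollary}\label{cor:flag}
Suppose that $G$ is linear. Let $Q$ be a parabolic subgroup of $G$ and $F$ any non-zero finite-dimensional representation of $Q$. All irreducible subquotients of $\Ind_Q^G(F)$ satisfy the conditions of Theorem \ref{thm:main} if and only if $P_H$ has an open orbit on $G/Q$.
\end{corollary}

The implications (4) $\Rightarrow$ (3) $\Rightarrow$ (2) $\Rightarrow$ (1) and (3) $\Rightarrow$ (5) follow the lines of Harish-Chandra's admissibility theorem. The work lies in deducing (4) from (1) or (5). These conditions see only continuous intertwining operators. They also give no bound on the multiplicities, so the polynomial identities used in \cite{Ki21} are not available. We proceed in three steps, none of which uses a classification.
\begin{enumerate}[label=(S\arabic*)]
\item On all modules of dimension at most $n$ with scalar central actions, an element of $\cU(\lieC{g})^H$ satisfies one monic equation of controlled degree. If each of these equations holds on some non-zero vector of $V$, then (4) follows.
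\item After an extension of scalars, the enveloping algebra contains operators that translate the infinitesimal character of $\lie{h}$, and all of whose products are non-zero.
\item Using Arthur's multiplier theorem, we show that a long product of these operators produces an integral of a real analytic family of eigenvectors. The eigenspaces have bounded dimension on a set of positive measure, and analyticity spreads the equations of (S1) over the whole family.
\end{enumerate}

The plan of the paper is the following. Section \ref{sec:criteria} contains the easy implications and a reformulation of (4). Steps (S1) and (S2) are carried out in Sections \ref{sec:rigid} and \ref{sec:shift}. Step (S3) occupies Sections \ref{sec:mult} and \ref{sec:necessity}, where the proof of Theorem \ref{thm:main} is completed. Theorem \ref{thm:WF} and Corollary \ref{cor:flag} are proved in Section \ref{sec:WF}.

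\subsection*{Notation and conventions}

We assume that $[G,G]$ has finite center, so that $G$ and $H$ belong to the Harish-Chandra class. The invariant form $(\cdot,\cdot)$ is $\theta$-invariant, positive definite on $\lie{p}$ and negative definite on $\lie{k}$. We extend it bilinearly, and use the Hermitian product $-(X,\theta\overline Y)$ on $\lieC{g}$. Let $H_\CC$ be the connected algebraic group with Lie algebra $\ad(\lieC{h})$. It is self-adjoint, hence reductive. A nilpotent element of a reductive Lie algebra is understood to lie in the derived algebra. For $h\in H$, let $|h|$ be the distance from $K_H$ to $hK_H$ in $H/K_H$.

We write $\cU=\cU(\lieC{g})$ and $\cA=\cU^H$. The centers of $\cU$ and $\cU(\lieC{h})$ are $\cZ(\lie{g})$ and $\cZ$. A subscript $d$ denotes the part of degree at most $d$. Put
\[
\cZ'=\cZ(\lie{g})\cZ,\qquad \cZ'_d=\sum_{i+j=d}\cZ(\lie{g})_i\cZ_j .
\]
Then $\cZ'$ is central in $\cA$. We identify $\gr\cU$ with the ring $\cO(\lieC{g})$ of polynomial functions, so that $\gr\cA=\cO(\lieC{g})^{H_\CC}$. The contragredient of $V$ is $V^\vee$, and $V(\tau)$ is the isotypic component of $\tau\in\widehat{K_H}$. The numbers (1)--(6) always refer to Theorems \ref{thm:main} and \ref{thm:WF}.

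\section{Criteria for finite multiplicities}\label{sec:criteria}

This section relates the three multiplicities to eigenspaces of $\cZ$ and proves that (4) is sufficient. For the general theory of $(\lie{g},K)$-modules and their globalizations, see \cite{Wa}.

\subsection{Multiplicities and eigenspaces}

Fix a Hilbert globalization $(\pi,\cH)$ of $V$ on which $K$ acts unitarily. If $V$ is unitarizable, we take $\pi$ unitary. Its space of smooth vectors is $V^\infty$.

\begin{lemma}\label{lem:eigen}
Assume \textup{(1)}. Let $\tau\in\widehat{K_H}$ and let $\chi$ be a character of $\cZ$. The continuous functionals on $V^\infty$ of $K_H$-type $\tau$ and $\cZ$-eigenvalue $\chi$ form a finite-dimensional space.
\end{lemma}

\begin{proof}
For such a functional $\eta$, the functions $h\mapsto\eta(\pi(h)v)$ have a left $K_H$-type and a $\cZ$-eigenvalue determined by $\tau$ and $\chi$. Let $\mathcal F_k$ be the Fr\'echet space of all $\varphi\in C^\infty(H)$ with this type and eigenvalue such that $e^{-k|h|}D\varphi(h)$ is bounded for every left-invariant differential operator $D$. Under right translation, $\mathcal F_k$ is a smooth representation of moderate growth.

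The $K_H$-finite vectors of $\mathcal F_k$ are real analytic. Taylor expansion at the identity therefore embeds them in the $K_H$-finite dual of a finitely generated $(\lie{h},K_H)$-module with an infinitesimal character, and this module depends only on $\tau$ and $\chi$. By Harish-Chandra's theorem, the dual has finite length. Let $V'_1,\dots,V'_p$ be its composition factors. By the Casselman--Wallach theorem, $\mathcal F_k$ has a filtration by closed subrepresentations whose quotients form a subfamily of the $(V_i')^\infty$. Hence
\[
\dim\Hom_H(V^\infty,\mathcal F_k)\le\sum_i\dim\Hom_H(V^\infty,(V'_i)^\infty)<\infty
\]
uniformly in $k$. Since $V^\infty$ has moderate growth, finitely many linearly independent $\eta$ give linearly independent elements of $\Hom_H(V^\infty,\mathcal F_k)$ for large $k$.
\end{proof}

Given $\tau$, let $M\simeq\Hom_{K_H}(\tau,V)$ be the space of highest weight vectors in $V(\tau)$ for a fixed Borel subalgebra of $\lie{k}_{H,\CC}$. It is a $\cU^{K_H}$-module. In the unitary case, let $\cH_\sigma$ be the fiber of \eqref{eq:integral} at $\sigma$. Since $M$ has countable dimension, we can choose the components $v_\sigma\in\cH_\sigma$ to depend linearly on $v\in M$. Let $M_\sigma$ be the image of $M$ in $\cH_\sigma$. The next lemma is a simple case of the disintegration used in \cite{Ki21}.

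\begin{lemma}\label{lem:disint}
For almost every $\sigma$, the space $M_\sigma$ is a quotient $\cA$-module of $M$ on which $\cZ$ acts by the infinitesimal character of $\sigma$, and it is dense in the space of highest weight vectors of type $\tau$ in $\cH_\sigma$.
\end{lemma}

\begin{proof}
The assertion on $\cZ$ holds because $M$ consists of smooth vectors. Density holds because $M$ is dense in the corresponding subspace of $\cH$. For $a\in\cA$ and $v,v'\in M$, we have $\langle Tav,v'\rangle=\langle Tv,a^*v'\rangle$ for $T\in\pi(H)$. The same then holds for all $T$ in the von Neumann algebra generated by $\pi(H)$, in particular for the projections given by Borel subsets of $\widehat H$. Thus
\[
\langle (av)_\sigma,v'_\sigma\rangle=\langle v_\sigma,(a^*v')_\sigma\rangle
\]
outside a null set, which can be chosen independently of $a,v,v'$. Taking $v'=av$, we see that $v_\sigma=0$ implies $(av)_\sigma=0$.
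\end{proof}

\begin{proposition}\label{prop:easy}
Suppose that $V(\tau)$ is generated by $n$ elements over $\cZ$. Then each of the three multiplicities is at most $n$ at every (respectively, almost every) irreducible representation containing $\tau$. In particular, \textup{(3)} implies \textup{(1)}, \textup{(2)} and \textup{(5)}. Also, \textup{(2)} implies \textup{(1)}.
\end{proposition}

\begin{proof}
If $V'$ contains $\tau$, then $k$ linearly independent homomorphisms $V\to V'$ give a surjection $V(\tau)\to V'(\tau)^k$. As $\cZ$ acts on the target by scalars, $k\le n$. Restriction to $V$ embeds $\Hom_H(V^\infty,V'^\infty)$ in $\Hom_{\lie{h},K_H}(V,V')$. Finally, Lemma \ref{lem:disint} gives $n_\pi(\sigma)\le\dim M_\sigma\le n$ for almost every $\sigma$ containing $\tau$.
\end{proof}

\subsection{Null cone and associated variety}

We shall use the following classical consequence of the Nullstellensatz, the Reynolds operator and the graded Nakayama lemma.

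\begin{fact}[Hilbert]\label{fact:Hilbert}
Let a reductive algebraic group $L$ act rationally by graded automorphisms on a finitely generated commutative graded algebra $O=\CC\oplus O_+$. Let $O'\subset O^L$ be a graded subalgebra. If $O^L_+$ vanishes on the common zeros of $O'_+$ in $\operatorname{Spec}O$, then $O^L$ is a finitely generated $O'$-module.
\end{fact}

\begin{lemma}\label{lem:KN}
One has $\lieC{p}\cap\cN(\lieC{g},H_\CC)=\cN(\lieC{p},K_{H,\CC})$.
\end{lemma}

\begin{proof}
Let $X$ belong to the left-hand side, and let $X'$ have minimal norm in $\overline{K_{H,\CC}X}$. Then $[\xi,X']$ is orthogonal to $X'$ for $\xi\in\lie{k}_{H,\CC}$. This also holds for $\xi\in\lieC{h}\cap\lieC{p}$, since then $[\xi,X']\in\lieC{k}$. So $X'$ is a critical point of the norm on $H_\CC X'$, hence a minimum by the Kempf--Ness theorem \cite{KN79}. As $X'\in\cN(\lieC{g},H_\CC)$, we get $X'=0$. The other inclusion is obvious.
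\end{proof}

\begin{definition}
Let $d\ge1$. A \emph{$d$-polynomial} is a polynomial $P(T)=T^k+z_1T^{k-1}+\dots+z_k$ with $k\ge1$ and $z_j\in\cZ'_{jd}$.
\end{definition}

\begin{proposition}\label{prop:integral}
Condition \textup{(4)} is equivalent to each of the following.
\begin{enumerate}[label=\upshape(\alph*)]
\item For all $d$, $a\in\cA_d$ and $\tau$, there is a $d$-polynomial $P$ with $P(a)V(\tau)=0$.
\item For all $d$ and $a\in\cA_d$, there is a $d$-polynomial $P$ such that $P(a)$ annihilates a non-zero vector of $V$.
\end{enumerate}
Moreover, \textup{(4)} implies \textup{(3)}, and \textup{(4)} holds for $V$ if and only if it holds for $V^\vee$.
\end{proposition}

\begin{proof}
Assume (4). Take a $K$-stable good filtration of $V$ and put $O=\cO(\lieC{g})/\operatorname{Ann}(\gr V)$. The common zeros of $(\gr\cZ)_+$ in $\AV(V)$ are the points with nilpotent projection. By Fact \ref{fact:Hilbert}, $O^{K_H}$ is finite over $\gr\cZ$. Since the module of covariants $\gr V(\tau)$ is finite over $O^{K_H}$, it is finite over $\gr\cZ$. Lift homogeneous generators, of degrees $e_i$, to $v_i\in V(\tau)$. They generate $V(\tau)$, which proves (3). For $a\in\cA_d$ we can write $av_i=\sum_j z_{ij}v_j$ with $z_{ij}\in\cZ_{d+e_i-e_j}$. The characteristic polynomial of $(z_{ij})$ is a $d$-polynomial, and it gives (a).

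Clearly (a) implies (b). Assume (b), and let $X\in\AV(V)$ have nilpotent projection. Then $X$ is nilpotent as well, so the degree $j$ symbol of any element of $\cZ'_j$ vanishes at $X$ for $j\ge1$. Let $f\in\gr\cA$ be homogeneous of degree $d\ge1$, with lift $a\in\cA_d$, and take $P$ as in (b). Every non-zero vector generates $V$, so the degree $kd$ symbol of $P(a)$ vanishes on $\AV(V)$. Its value at $X$ is $f(X)^k$. Hence $X\in\cN(\lieC{g},H_\CC)$, and (4) follows from Lemma \ref{lem:KN}.

Finally, the principal anti-automorphism of $\cU$ preserves $\cA_d$ and $\cZ'_d$, and $V(\tau)$ pairs non-degenerately with $V^\vee(\tau^\vee)$. So (a) passes from $V$ to $V^\vee$.
\end{proof}

\section{Finite-dimensional modules of $\cU(\lieC{g})^H$}\label{sec:rigid}

Our aim here is to construct the polynomials needed in Proposition \ref{prop:integral} (b). They will not depend on $V$.

\begin{theorem}\label{thm:rigid}
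Let $n,d\ge1$ and $a\in\cA_d$. There is a $d$-polynomial $P$ such that $P(a)$ annihilates every $\cA$-module of dimension at most $n$ on which $\cZ'$ acts by scalars.
\end{theorem}

For the algebras $(\cU/I)^H$, Kitagawa \cite{Ki21} passed from polynomial identities to Poisson commutativity, and then to finiteness over $\cZ$ by results of Losev \cite{Lo09}. Theorem \ref{thm:rigid} follows the same route, but for arbitrary $\cA$-modules. Its geometric input is the next lemma, which reflects the known finiteness of the number of symplectic leaves of a Hamiltonian reduction. The Poisson bracket on $\cO(\lieC{g})$ is $\{f,g\}(X)=(X,[\nabla f(X),\nabla g(X)])$.

\begin{lemma}\label{lem:Poisson}
Let $X\in\lieC{g}$ have a closed $H_\CC$-orbit. Suppose that $X$ and $\pr(X)$ are nilpotent and that $\{f,g\}(X)=0$ for all $f,g\in\gr\cA$. Then $X=0$.
\end{lemma}

\begin{proof}
The stabilizer $L$ of $X$ in $H_\CC$ is reductive by Matsushima's theorem. By the Jacobson--Morozov theorem, there are $h_1\in\lieC{g}$ and $h_2\in\lieC{h}$ with $[h_1,X]=X$ and $[h_2,\pr X]=\pr X$. Projecting to the invariants, we may assume that both are fixed by $L$. Put $\xi=h_1-h_2$. Then
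\[
[\xi,X]=X-[h_2,X],\qquad \pr[\xi,X]=0 .
\]
The second equality says that $(\xi,[\lieC{h},X])=0$. Thus $\xi$ is an $L$-invariant conormal vector to the orbit, and it extends to an invariant section of the conormal bundle. Let $I$ be the ideal of the orbit. The map $I^{H_\CC}\to(I/I^2)^{H_\CC}$ is surjective, so there is $g\in\gr\cA$ with $\nabla g(X)=\xi$. For homogeneous $f\in\gr\cA$, invariance and Euler's formula give
\[
0=\{f,g\}(X)=(\nabla f(X),X-[h_2,X])=\deg(f)f(X).
\]
So $X$ lies in the null cone, whose only closed orbit is $\{0\}$.
\end{proof}

The use of traces in the following proof is modeled on Gabber's proof of the involutivity of characteristic varieties \cite{Ga81}.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
A product of $d$-polynomials is a $d$-polynomial, so it is enough to treat modules of dimension exactly $n$. We may assume that one exists. Form the Rees algebras
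\[
R=\bigoplus_j\cA_j\hbar^j\ \supset\ R'=\bigoplus_j\cZ'_j\hbar^j .
\]
Since $R/\hbar R=\gr\cA$, the algebra $R$ is finitely generated. The homomorphisms $\rho\colon R\to\Mat_n(\CC)$ with $\rho(R')\subset\CC$ form an affine variety. Let $\mathcal X$ be the closure of its subset $\{\rho(\hbar)\ne0\}$. The grading of $R$ induces a grading $\cO(\mathcal X)=\CC\oplus\cO(\mathcal X)_+$, and $\mathrm{GL}_n$ acts by conjugation. Put $O=\cO(\mathcal X)^{\mathrm{GL}_n}$. Evaluation gives a graded homomorphism $R'\to O$. We claim that $O$ is finite over $R'$.

Let $\rho\in\mathcal X$ vanish on $R'_+$. As $\hbar\in R'_+$, it is a representation of $\gr\cA$. For $b\in\cA_i$ and $b'\in\cA_j$, the element $c=[b,b']\hbar^{i+j-1}$ lies in $R$, and $\hbar c$ is a commutator. The trace of $c$ therefore vanishes wherever $\hbar\ne0$, hence on all of $\mathcal X$. This means that $\tr\rho(\{f,g\})=0$ for $f,g\in\gr\cA$.

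Let $y_1,\dots,y_p\in\operatorname{Spec}(\gr\cA)$ be the distinct joint eigenvalues of $\rho$, with multiplicities $n_1,\dots,n_p$. We have shown that $\sum_j n_j\{f,g\}(y_j)=0$. Replace $f$ by $ef$, where $e-1$ vanishes to second order at one $y_j$ and $e$ vanishes to second order at the others. We obtain $\{f,g\}(y_j)=0$ for each $j$. Let $X$ be a point of the closed orbit over $y_j$. Since $\rho(R'_+)=0$, both $X$ and $\pr(X)$ are nilpotent. Lemma \ref{lem:Poisson} gives $X=0$.

Consequently $\rho(R_+)$ is strictly upper triangular in some basis. The orbit closure of $\rho$ thus contains the representation that vanishes on $R_+$, and so $O_+$ vanishes at $\rho$. The claim follows from Fact \ref{fact:Hilbert}.

Let $q\in O[T]$ be the characteristic polynomial of $\rho(a\hbar^d)$, and give $T$ degree $d$. The graded ring $O[T]/(q)$ is finite over $R'$. Hence $T$ satisfies in this ring a homogeneous monic equation with coefficients in $R'$. By the Cayley--Hamilton theorem, $a\hbar^d$ satisfies that equation in every $\rho\in\mathcal X$. Setting $\hbar=1$ gives $P$.
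\end{proof}

\section{Shift operators}\label{sec:shift}

We now construct operators that translate the infinitesimal character of $\lie{h}$. They are in the spirit of Mickelsson's step algebras and of the Harish-Chandra subalgebras of \cite{DFO94}. That the support of $\cZ$ on $V$ is a union of affine subspaces is due to Kitagawa \cite{Ki24}. We need in addition that products of the operators do not vanish, and our argument gives both facts at once.

Until the end of Section \ref{sec:necessity}, we fix $\tau$ with $M\neq0$.

\subsection{Extension of scalars}

Take a $\theta$-stable maximally split Cartan subalgebra $\lie{j}$ of $\lie{h}$, and put $\lie{t}=i(\lie{j}\cap\lie{k})\oplus(\lie{j}\cap\lie{p})$. This is a Euclidean space, which we identify with its dual. All weights of $\lie{t}$ in $\cU$ are real. Let $W$ be the Weyl group of $(\lieC{h},\lieC{t})$, let $\ell=|W|$, and put $S=\cO(\lieC{t})$. We regard $x\in\lie{t}$ also as the element $\lambda\mapsto(\lambda,x)$ of $S$. The Harish-Chandra isomorphism gives $\cZ=S^W$. Let $\Gamma$ be the group of maps $\lambda\mapsto w\lambda+\mu$ with $w\in W$ and $\mu\in\lie{t}$.

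Fix a basis $p_1,\dots,p_\ell$ of $S$ over $\cZ$. For $s\in S$, define $[s]\in\Mat_\ell(\cZ)$ by $sp_j=\sum_ip_i[s]_{ij}$. Then $s$ acts on
\[
\tM=S\otimes_\cZ M=M^\ell
\]
by $[s]$. Let $\cB$ be the image of $\Mat_\ell(\cU^{K_H})$ in $\End(\tM)$. It contains the action of $S$ and the diagonal action of $\cA$, and these two commute.

The ring $\cB$ is Noetherian, because $\gr\cU^{K_H}$ is finitely generated. It is also \emph{dense}: any linear operator on $\tM$ agrees on a given finite-dimensional subspace with an element of $\cB$. Indeed, let $\iota_j\in\Hom_{K_H}(\tau,V)$ be linearly independent and let $\iota'_j$ be arbitrary. By Jacobson's density theorem, there is $b\in\cU$ with $b\iota_j=\iota'_j$, and we may average $b$ over $K_H$.

\begin{fact}[Kostant; Bernstein--Gelfand {\cite[Theorem 2.5]{BG80}}]\label{fact:BG}
Let $E$ be a finite-dimensional completely reducible $\lieC{h}$-module. Suppose that $z_k,z_k'\in\cZ$ satisfy $\sum_kz_k(\lambda+\mu)z'_k(\lambda)=0$ for all $\lambda\in\lieC{t}$ and all weights $\mu$ of $E$. Then $\sum_kz_k(e\otimes z'_ky)=0$ for every $e\in E$ and every element $y$ of any $\lieC{h}$-module.
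\end{fact}

\begin{definition}
Let $\gamma\in\Gamma$. A non-zero linear operator $c$ on an $S$-module is a \emph{shift of type $\gamma$} if $sc=c\,(s\circ\gamma)$ for all $s\in S$. If $\gamma$ is the translation by $\mu$, we call $c$ a \emph{$\mu$-shift}.
\end{definition}

A non-zero product of shifts of types $\gamma$ and $\gamma'$ is a shift of type $\gamma\gamma'$.

\begin{lemma}\label{lem:graphs}
For each $b\in\cB$, there is a finite set $F\subset\Gamma$ such that $\sum_ks_kbs'_k=0$ whenever $\sum_k(s_k\circ\gamma)s_k'=0$ for all $\gamma\in F$. Every non-zero $S$-subbimodule of $\cB$ contains a shift.
\end{lemma}

\begin{proof}
Represent $b$ by a matrix, and let $E\subset\cU$ be a finite-dimensional $\ad(\lie{h})$-stable subspace containing its entries. Let $J$ be the kernel of
\[
\cZ\otimes\cZ\to\prod_\mu S,\qquad z\otimes z'\mapsto\bigl(z(\cdot+\mu)z'\bigr)_\mu,
\]
where $\mu$ runs over the weights of $E$. Multiplication $E\otimes\cU\to\cU$ is a homomorphism of left $\lieC{h}$-modules, so $J$ annihilates $b$ by Fact \ref{fact:BG}. Hence so does the ideal $J(S\otimes S)$. Its zero set is a finite union of graphs $\{(\gamma\lambda,\lambda)\}$, and we take $F$ to be the set of these $\gamma$.

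For the first assertion, it remains to see that this ideal is radical. Since $S\otimes S$ is free over $\cZ\otimes\cZ$, the quotient embeds in $\prod_\mu S\otimes_{\cZ\otimes\cZ}(S\otimes S)$. Each factor is free over $S$, and its fiber at $\lambda$ is reduced when $\lambda$ and $\lambda+\mu$ are regular. So each factor is reduced.

Let $I_1,\dots,I_p$ be the ideals of the graphs. Their product annihilates $b$. If $b\ne0$, choose $j$ minimal with $I_j\cdots I_1b=0$. Any non-zero element of $I_{j-1}\cdots I_1b$ is then a shift.
\end{proof}

\subsection{Shifts with non-zero products}

We borrow a device from the proof of Goldie's theorem. Among all shifts in $\cB$, choose one, $u$, whose left annihilator in $\cB$ is maximal. Let $\gamma_0$ be a type of $u$, and put
\[
N=u\tM,\qquad \cC=\{b|_N: b\in\cB,\ bu\in u\cB\}.
\]
Then $\cC$ is a subalgebra of $\End(N)$ containing the actions of $S$ and of $u\cB$. In particular, it is dense. The first assertion of Lemma \ref{lem:graphs} passes to $\cC$ by restriction, and the second follows from it as before.

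\begin{lemma}\label{lem:nonzero}
If $c,c'\in\cC$, $c\ne0$ and $c'$ is a shift, then $cc'\ne0$.
\end{lemma}

\begin{proof}
Write $c=b|_N$ and $c'=b'|_N$. Then $b'u$ is a shift lying in $u\cB$. Its left annihilator contains that of $u$, so the two are equal. Since $bu\ne0$, we get $bb'u\ne0$.
\end{proof}

An element of $S$ that is non-zero on $N$ is a $0$-shift. By Lemma \ref{lem:nonzero}, the annihilator of $N$ in $S$ is therefore a prime ideal $I_Y$. Let $Y\subset\lieC{t}$ be its zero set. Let $\lie{b}\subset\lie{t}$ be the span of all $\mu$ such that $\cC$ contains a $\mu$-shift.

\begin{theorem}\label{thm:shift}
One has $Y=\lambda_0+\lieC{b}$ for some $\lambda_0\in\lieC{t}$ orthogonal to $\lie{b}$. If $a\in\cA$ and $aN\ne0$, there are $b\in\cB$ and $\mu\in\lie{b}$ such that $ba|_N$ is a $\mu$-shift in $\cC$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:nonzero}, the types of the shifts in $\cC$ form a monoid $\Sigma\subset\Gamma$. Its image in the finite group $W$ is a subgroup. Let $\gamma_1,\dots,\gamma_p\in\Sigma$ represent the elements of this subgroup.

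Let $c\in\cC$ be a shift of type $\gamma$. For $s\in I_Y$ we have $c(s\circ\gamma)=sc=0$, so $s\circ\gamma\in I_Y$ by Lemma \ref{lem:nonzero}. Thus $\gamma Y\subset Y$. Taking Zariski closures, we get $Y+\lieC{b}=Y$. It remains to show that each $x\in\lie{t}$ orthogonal to $\lie{b}$ is constant on $Y$.

For $\gamma\in\Sigma$, some $\gamma\gamma_j$ is a translation by an element of $\lie{b}$. Hence $x\circ\gamma$ is one of the functions $x_j=x\circ\gamma_j^{-1}$. For $s\in S$ define $\partial_s(c)=xc-cs$. These operators on $\cC$ commute, and $\partial_s$ depends only on $s|_Y$. The kernel of $\partial_s$ is a subbimodule. If it is non-zero, it contains a shift $c$, of type $\gamma$ say. Then $c(x\circ\gamma-s)=0$, so $s=x_j$ on $Y$ for some $j$. Thus $\partial_s$ is either injective or equal to some $\partial_{x_j}$ with $s|_Y=x_j|_Y$.

By Lemma \ref{lem:graphs}, each $c\in\cC$ is annihilated by a product of operators $\partial_s$ over finitely many \emph{distinct} functions $s\in x\circ\Gamma$. We may drop the injective factors. At most $\ell$ elements of $x\circ\Gamma$ have a given restriction to $Y$, because the linear part and the restriction determine the function. Therefore $\prod_j\partial_{x_j}^{\ell}$ annihilates all of $\cC$. By density, it annihilates $\End(N)$. The action of $\End(N)\otimes\End(N)^{\mathrm{op}}$ on $\End(N)$ is faithful, as one sees on operators of rank one. Hence
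\[
\prod_j(x\otimes1-1\otimes x_j)^\ell=0\quad\text{in }\cO(Y)\otimes\cO(Y).
\]
This ring is a domain, so one factor vanishes and $x$ is constant on $Y$.

For the second assertion, note that $(u\cB a)|_N$ is an $S$-subbimodule of $\cC$. It is non-zero by density, so it contains a shift, of type $\gamma$ say. Choose $j$ such that $\gamma_j\gamma$ is a translation, and multiply on the left by a shift of type $\gamma_j$. The product is non-zero by Lemma \ref{lem:nonzero}.
\end{proof}

Put $r=\dim\lie{b}$. We fix a basis $\mu_1,\dots,\mu_r$ of $\lie{b}$ and elements $b_1,\dots,b_r\in\cB$ such that $b_j|_N$ is a $\mu_j$-shift in $\cC$. We set
\[
\nu_0=0,\qquad \nu_j=\mu_1+\dots+\mu_j\quad(1\le j\le r).
\]

\section{Multipliers}\label{sec:mult}

In this section the action of $\lie{t}\subset S$ is integrated on smooth vectors. Let $M^\infty$ be the closure of $M$ in $V^\infty$, and put $\tM^\infty=(M^\infty)^\ell$. The action of $\cB$ extends to $\tM^\infty$ by continuity. We write $\|\cdot\|$ for the norm of $\cH^\ell$.

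Let $\lambda_\sigma\in\lieC{t}/W$ be the infinitesimal character of $\sigma$, and let $\widehat H_\tau$ be the set of $\sigma\in\widehat H$ containing $\tau$. Real and imaginary parts in $\lieC{t}$ are taken with respect to $\lie{t}$. Since $S$ is integral over $\cZ$, for each $k$ there is a finite set $F\subset\cZ$ with
\begin{equation}\label{eq:dominate}
(1+|\lambda|)^k\le\sum_{z\in F}|z(\lambda)|\qquad(\lambda\in\lieC{t}).
\end{equation}

\begin{fact}\label{fact:tube}
There is $R_0$ such that $|\re\lambda_\sigma|\le R_0$ on $\widehat H_\tau$. For large $k$, the function $(1+|\lambda_\sigma|)^{-k}$ is integrable over $\widehat H_\tau$ for the Plancherel measure $d\sigma$ of $H$.
\end{fact}

Indeed, only finitely many discrete series of standard Levi subgroups induce to representations containing $\tau$. The real part of the continuous Langlands parameter of a unitary representation is bounded \cite[Chapter IV, \S5]{BW00}, and the Plancherel densities grow polynomially \cite[Chapter 13]{Wa}.

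For $L\ge0$, put $H_L=\{h\in H:|h|\le L\}$. Let $\mathcal P_L$ be the space of $W$-invariant entire functions $\psi$ on $\lieC{t}$ with $|\psi(\lambda)|\le C(1+|\lambda|)^ke^{L|\re\lambda|}$ for some $C$ and $k$. These are the Laplace transforms of the invariant distributions on $\lie{t}$ supported in the ball of radius $L$. Put
\[
|\psi|_k=\sup_{|\re\lambda|\le R_0}(1+|\lambda|)^{-k}|\psi(\lambda)|.
\]

\begin{fact}[Arthur {\cite[Theorem III.4.2]{Ar83}}; see also \cite{De84}]\label{fact:Arthur}
Let $\psi\in\mathcal P_L$, and let $f\in C_c^\infty(H)$ be $K_H$-finite on both sides and supported in $H_{L'}$. There is $f_\psi\in C_c^\infty(H)$, also $K_H$-finite on both sides and supported in $H_{L+L'}$, such that $\sigma(f_\psi)=\psi(\lambda_\sigma)\sigma(f)$ for every irreducible admissible $\sigma$.
\end{fact}

Let $e_\tau$ be the idempotent measure on $K_H$ attached to $\tau$.

\begin{lemma}\label{lem:mult}
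The action of $\cZ$ on $M^\infty$ extends to an action of the algebra $\bigcup_L\mathcal P_L$ by continuous operators commuting with $\cA$. For $v\in M^\infty$, $\psi\in\mathcal P_L$ and any continuous seminorm $q$, one has
\[
q(\psi v)\le C_{q,k,L,v}\,|\psi|_k,\qquad \|\psi v\|\le C_{k,v}\,e^{R_1L}|\psi|_k,
\]
where $R_1$ depends only on $\pi$ and $H$. If $\pi$ is unitary, then $(\psi v)_\sigma=\psi(\lambda_\sigma)v_\sigma$ almost everywhere.
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(H)$ put $\check f(h)=f(h^{-1})$ and
\[
\Psi(f)=\int_{\widehat H_\tau}\psi(\lambda_\sigma)\tr\bigl(\sigma(e_\tau)\sigma(\check f)\bigr)\,d\sigma .
\]
The rank of $\sigma(e_\tau)$ is at most $(\dim\tau)^2$. By \eqref{eq:dominate} and Fact \ref{fact:tube}, for each $k$ there is a finite set $F\subset\cZ$, independent of $\psi$, such that
\begin{equation}\label{eq:Psi}
|\Psi(f)|\le|\psi|_k\sum_{z\in F}\|zf\|_{L^1}.
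\end{equation}
So $\Psi$ is a distribution. If $f$ is $K_H$-finite on both sides, the Plancherel inversion formula gives $\Psi*f=(e_\tau*f)_\psi$. Such $f$ are dense among the smooth functions supported in $H_\varepsilon$. Fact \ref{fact:Arthur} therefore shows that $\Psi$ is supported in $H_L$ and that $\sigma(\Psi)=\psi(\lambda_\sigma)\sigma(e_\tau)$ for all $\sigma\in\widehat H$.

A compactly supported distribution is determined by its action in all $\sigma\in\widehat H$. Hence $\psi\mapsto\Psi$ is multiplicative, it sends $z\in\cZ$ to $z*e_\tau$, and $\Psi$ commutes with $K_H$. We define $\psi v=\pi(\Psi)v$. The formula for $(\psi v)_\sigma$ follows by disintegrating $\pi(f*\Psi)v$ for $f$ in an approximate identity.

For the estimates, let $\beta_L$ be the convolution of the indicator function of $H_{L+2}$ with a fixed smooth probability density supported in $H_1$. It equals $1$ on $H_{L+1}$ and is supported in $H_{L+3}$. Its left-invariant derivatives are bounded uniformly in $L$. Apply \eqref{eq:Psi} to $f(h)=\beta_L(h)\eta(\pi(h)v)$, where $\eta$ is any functional dominated by $q$. We obtain
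\[
q(\psi v)\le C_k|\psi|_k\operatorname{vol}(H_{L+3})\sup_{h\in H_{L+3}}\sum_Dq(\pi(h)Dv),
\]
where $D$ runs over a finite subset of $\cU(\lieC{h})$ depending only on $k$. Both estimates follow, since the volume and the operator norm of $\pi(h)$ grow at most exponentially.
\end{proof}

We next extend $s\mapsto[s]$ to entire functions. The matrix $\Pi=(p_i\circ w)_{w,i}$ has non-zero determinant, and $[s]=\Pi^{-1}\operatorname{diag}(s\circ w)\Pi$. For a non-zero polynomial $D$ and an entire function $g$, one has the elementary division inequality $|g(\lambda)|\le C_D\sup_{|\lambda'-\lambda|\le1}|(Dg)(\lambda')|$. Taking $D=\det\Pi$, we find $C$ and $k_0$ with
\begin{equation}\label{eq:matrix}
|[s]_{ij}(\lambda)|\le C(1+|\lambda|)^{k_0}\max_{w\in W}\sup_{|\lambda'-\lambda|\le1}|s(w\lambda')|.
\end{equation}
Using Taylor series, we can thus define $[s]$ for entire $s$. The extension is multiplicative, the entries are invariant entire functions, and \eqref{eq:matrix} remains true.

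For $x\in\lie{t}$, let $e^x$ be the function $\lambda\mapsto e^{(\lambda,x)}$. By \eqref{eq:matrix}, the entries of $[e^x]$ lie in $\mathcal P_{|x|}$. Let $E(x)$ be the operator on $\tM^\infty$ given by this matrix.

\begin{proposition}\label{prop:E}
The operators $E(x)$ commute with $S$ and $\cA$, and $E(0)=1$. There is a constant $R$ such that the following hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item For $m\in\tM^\infty$, the map $x\mapsto E(x)m$ is continuously differentiable, with derivative $yE(x)m$ in the direction $y$.
\item $\|E(x)m\|\le C_me^{R|x|}$ for $m\in\tM^\infty$.
\item If $b\in\cB$ and $b|_N$ is a $\mu$-shift in $\cC$, then $E(x)bm=e^{(\mu,x)}bE(x)m$ for $m\in N$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first sentence follows from Lemma \ref{lem:mult}. By \eqref{eq:matrix}, the entries $\psi$ of $[e^x]$ satisfy $|\psi|_{k_0}\le Ce^{(R_0+1)|x|}$. This gives (ii) with $R=R_0+R_1+1$. Likewise, the entries $\psi$ of $[e^{x+y}-e^x-ye^x]$ satisfy $|\psi|_{k_0+2}=O(|y|^2)$ as $y\to0$, which gives (i).

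Let $c\in\cB$ be a shift of type $\lambda\mapsto w\lambda+\mu'$. Then $xc=c\,(w^{-1}x+(\mu',x))$ on $\tM^\infty$. By (i), the function
\[
t\mapsto e^{t(\mu',x)}E((1-t)x)\,c\,E(tw^{-1}x)m
\]
has derivative zero; the product rule is justified by the Banach--Steinhaus theorem. Hence $E(x)c=e^{(\mu',x)}cE(w^{-1}x)$. Now apply this to $c=u$ and to $c=bu$, whose types are $\gamma_0$ and $\gamma_0+\mu$. Comparing the two formulas gives $E(x)bu=e^{(\mu,x)}bE(x)u$, which is (iii).
\end{proof}

\section{Necessity of the criterion}\label{sec:necessity}

We prove (1) $\Rightarrow$ (4) and (5) $\Rightarrow$ (4). The essential point is that $R$ in Proposition \ref{prop:E} (ii) does not depend on the vector, while shifts change the exponent by arbitrarily large amounts. If $r=0$, Lebesgue measure on $\lie{b}$ means the unit mass at the origin.

\subsection{Smooth representations}

\begin{theorem}\label{thm:smooth}
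Condition \textup{(1)} implies \textup{(4)}.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:integral}, it is enough to assume (1) for $V^\vee$ and to prove condition (b) of that proposition for $V$. Let $V^{-\infty}\supset\cH$ be the continuous dual of $(V^\vee)^\infty$. Below, $v$ ranges over $((V^\vee)^\infty)^\ell$. Elements of $\cB$ are represented by matrices over $\cU$ and moved to $v$ by transposition.

The simplex with vertices $\nu_0,\dots,\nu_r$ contains a ball in $\lie{b}$, with center $\nu$ and radius $\varepsilon>0$ say. Thus $\min_j(\nu_j,x)\le(\nu,x)-\varepsilon|x|$ for $x\in\lie{b}$. Choose an integer $k$ with $k\varepsilon\ge R+1$. By Lemma \ref{lem:nonzero}, there is $m_0\in N$ with
\[
m=b_1^k\cdots b_r^k\,m_0\ne0 .
\]
For $0\le j\le r$, Proposition \ref{prop:E} (iii) gives
\[
E(x)m=e^{k(\nu_j,x)}\,b_1^k\cdots b_j^k\,E(x)\,b_{j+1}^k\cdots b_r^k\,m_0 .
\]
Use Proposition \ref{prop:E} (ii) with the best $j$ for each $x$. We find a continuous seminorm $q$ such that
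\[
g_v(x)=e^{-k(\nu,x)}\langle E(x)m,v\rangle\quad\text{satisfies}\quad|g_v(x)|\le q(v)e^{-|x|}\qquad(x\in\lie{b}).
\]
For $\xi\in\lie{b}$, we can therefore define $m_\xi\in(V^{-\infty})^\ell$ by
\[
\langle m_\xi,v\rangle=\int_{\lie{b}}g_v(x)e^{-i(\xi,x)}dx .
\]
This is a real analytic function of $\xi$.

We have $I_Ym_\xi=0$, because $m\in N$. Proposition \ref{prop:E} (i) and integration by parts give $ym_\xi=(k\nu+i\xi,y)m_\xi$ for $y\in\lie{b}$. By Theorem \ref{thm:shift}, $S$ acts on $m_\xi$ by evaluation at $\lambda_0+k\nu+i\xi$. Hence the $\ell$ components of $m_\xi$ lie in the space $\mathcal E_\xi$ of vectors in $V^{-\infty}$ of type $\tau$ with this infinitesimal character for $\lie{h}$.

Each $\mathcal E_\xi$ is an $\cA$-module on which $\cZ'$ acts by scalars, and it is finite dimensional by Lemma \ref{lem:eigen}. So for some $n$, the set $\{\xi:\dim\mathcal E_\xi\le n\}$ is not a null set. Given $a\in\cA_d$, take $P$ from Theorem \ref{thm:rigid} for this $n$. Then $\langle P(a)m_\xi,v\rangle$ vanishes on that set, hence for all $\xi$ by analyticity. Fourier inversion at $x=0$ gives $\langle P(a)m,v\rangle=0$ for all $v$. Thus $P(a)$ annihilates the components of $m$, one of which is a non-zero vector of $V$.
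\end{proof}

\subsection{Unitary representations}

Assume that $\pi$ is unitary. We must now compare an analytic family as above with the measure $\omega$. Two lemmas prepare for this.

\begin{lemma}\label{lem:walls}
There is a finite union $\mathcal W$ of proper affine subspaces of $\lie{b}$ with the following property. If $\zeta\in\lieC{b}$ and $\lambda_0+\zeta$ is the infinitesimal character of some $\sigma\in\widehat H$, then $\re\zeta=0$ or $\im\zeta\in\mathcal W$.
\end{lemma}

\begin{proof}
Put $\lambda=\lambda_0+\zeta$. Since $\sigma$ is unitary, $\lambda$ is $W$-conjugate to $\theta(\re\lambda)-i\theta(\im\lambda)$. So some $s\in\theta W$ fixes $\re\lambda$ and sends $\im\lambda$ to $-\im\lambda$. If $s=-1$ on $\lie{b}$, then $\re\lambda$ is orthogonal to $\lie{b}$, that is, $\re\zeta=0$. Otherwise $\im\zeta$ lies in $\{\xi\in\lie{b}:(s+1)(\im\lambda_0+\xi)=0\}$, which is empty or a proper affine subspace.
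\end{proof}

\begin{lemma}\label{lem:separate}
There are $\delta\in S\setminus I_Y$ and finitely many $s_j,s'_j\in S$ with the following property. Let $m$ be an element of an $\cO(Y)$-module on which $\cZ$ acts by a character $\chi$, and let $\lambda$ run over the points of $Y$ above $\chi$. Then $S$ acts on $m^\lambda=\sum_js_j(\lambda)s_j'm$ by evaluation at $\lambda$, and $\delta m=\sum_\lambda m^\lambda$.
\end{lemma}

\begin{proof}
The domain $\cO(Y)$ is finite over the image of $\cZ$, and the extension of fraction fields is separable. Multiplying the separability idempotent by a suitable element of $\cZ$, we obtain $e=\sum_js_j\otimes s_j'\in\cO(Y)\otimes_\cZ\cO(Y)$ with $(s\otimes1)e=(1\otimes s)e$ for all $s$, and with $\delta_0=\sum_js_js_j'\ne0$. Hence $e_\lambda=\sum_js_j(\lambda)s_j'$ maps the module into its $\lambda$-eigenspace.

The module is the direct sum of its generalized eigenspaces, since $\cO(Y)$ acts through a quotient of dimension at most $\ell$. The operator $e_\lambda$ preserves each of them, so it vanishes on all except the one for $\lambda$. If $\delta_0(\lambda)\ne0$, then $e_\lambda$ is invertible on that one. It is then an eigenspace, and $e_\lambda$ acts on it by $\delta_0(\lambda)$. If $\delta_0(\lambda)=0$, then $\delta_0^\ell$ annihilates it. Thus $\delta_0^{\ell+1}$ acts as $\sum_\lambda\delta_0(\lambda)^\ell e_\lambda$. Put $\delta=\delta_0^{\ell+1}$, replace $s_j$ by $\delta_0^\ell s_j$, and lift everything to $S$.
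\end{proof}

\begin{theorem}\label{thm:unitary}
Condition \textup{(5)} implies \textup{(4)}.
\end{theorem}

\begin{proof}
By (5), there is a conull Borel set $\Omega\subset\widehat H_\tau$ on which Lemma \ref{lem:disint} holds and $M_\sigma$ is finite dimensional. Consider the non-empty open set
\[
\Xi=\{\xi\in\lie{b}:\operatorname{dist}(\xi,\mathcal W)>R_0+1\}.
\]
Let $\Xi_n$ consist of the $\xi\in\Xi$ such that $\dim M_\sigma\le n$ for every $\sigma\in\Omega$ with infinitesimal character $\lambda_0+i\xi$. The map $\sigma\mapsto\lambda_\sigma$ is Borel with finite fibers, so the $\Xi_n$ are Borel sets covering $\Xi$. Fix $n$ such that $\Xi_n$ has positive Lebesgue measure.

Let $a\in\cA_d$, take $P$ from Theorem \ref{thm:rigid}, and put $a'=P(a)$. By Proposition \ref{prop:integral}, it is enough to show that $a'N=0$. Suppose that $a'N\neq0$.

\emph{Step 1: a matrix coefficient with exponential decay.}
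By Theorem \ref{thm:shift}, some $ba'|_N$ is a $\mu$-shift in $\cC$. Choose $\varepsilon>0$ with $\max_j|(\nu_j,x)|\ge\varepsilon|x|$ on $\lie{b}$, and an integer $k$ with $k\varepsilon\ge R+|\mu|+1$. For $m_0\in N$ and $v_0\in\tM$, put
\[
\phi(x)=\bigl\langle b_r^k\cdots b_1^k\,ba'\,E(x)\,\delta\,b_1^k\cdots b_r^k\,m_0,\ v_0\bigr\rangle\qquad(x\in\lie{b}),
\]
using the inner product of $\cH^\ell$. By Lemma \ref{lem:nonzero}, we can choose $m_0$ and $v_0$ with $\phi(0)\ne0$.

By Proposition \ref{prop:E} (iii), moving $E(x)$ to the right past $\delta b_1^k\cdots b_j^k$ produces the factor $e^{k(\nu_j,x)}$. Moving it to the left past $b_j^k\cdots b_1^kba'$ produces $e^{-(k\nu_j+\mu,x)}$. In either case, transfer the operators standing to the left of $E(x)$ to $v_0$ by taking adjoints, and apply Proposition \ref{prop:E} (ii). The best of these bounds is
\[
|\phi(x)|\le Ce^{-|x|}.
\]
Hence the Fourier transform $\widehat\phi$ is real analytic on $\lie{b}$ and not identically zero.

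\emph{Step 2: its spectral measure.}
We have $\phi(x)=\langle E(x)\delta m,v\rangle$ with $m=a'b_1^k\cdots b_r^km_0$ and some $v\in\tM$. Note that $I_Ym=0$. Apply Lemma \ref{lem:separate} to $m_\sigma\in M_\sigma^\ell$ for $\sigma\in\Omega$. By Lemma \ref{lem:mult}, $E(x)$ acts in the fiber at $\sigma$ by the matrix $[e^x](\lambda_\sigma)$. As one sees from the Taylor series, this matrix multiplies $m_\sigma^\lambda$ by $e^{(\lambda,x)}$. Therefore
\[
\phi(x)=\int_\Omega\sum_\lambda e^{(\lambda,x)}\langle m_\sigma^\lambda,v_\sigma\rangle\,d\omega(\sigma)=\int_{\lieC{b}}e^{(\zeta,x)}d\kappa(\zeta),
\]
where $\kappa$ is the image of the measure $\langle m_\sigma^\lambda,v_\sigma\rangle d\omega(\sigma)$ under $(\sigma,\lambda)\mapsto\zeta=\lambda-\lambda_0$.

By \eqref{eq:dominate} and the formula for $m_\sigma^\lambda$, there is a finite set $F\subset\tM$ with $\sum_\lambda\|m^\lambda_\sigma\|\le\sum_{m'\in F}\|m'_\sigma\|$. So $\kappa$ is a finite complex measure. It is concentrated on $|\re\zeta|\le R_0$ by Fact \ref{fact:tube}. By the choice of $P$, we have $m_\sigma=0$ whenever $\dim M_\sigma\le n$. Hence the restriction of $\kappa$ to $i\Xi_n$ is zero.

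\emph{Step 3: comparison.}
With a suitable normalization of $dx$, we have for $t>0$ and $\xi\in\lie{b}$
\[
\int_{\lie{b}}\phi(x)e^{-i(\xi,x)-|x|^2/4t}dx=t^{r/2}\int_{\lieC{b}}e^{t(\zeta-i\xi,\zeta-i\xi)}d\kappa(\zeta).
\]
As $t\to\infty$, the left-hand side tends uniformly to $\widehat\phi(\xi)$. Write $\kappa=\kappa_0+\kappa_1$, where $\kappa_0$ is the restriction to $i\lie{b}$. By Lemma \ref{lem:walls}, $\kappa_1$ is concentrated on $\im\zeta\in\mathcal W$. For such $\zeta$ and for $\xi\in\Xi$,
\[
\re(\zeta-i\xi,\zeta-i\xi)=|\re\zeta|^2-|\im\zeta-\xi|^2\le-1 .
\]
So the contribution of $\kappa_1$ tends to zero uniformly on $\Xi$. The contribution of $\kappa_0$ is a positive constant times its convolution with a Gaussian approximate identity. It follows that on $\Xi$ the measure $\widehat\phi(\xi)d\xi$ is a constant multiple of $\kappa_0$. By Step 2, $\widehat\phi$ vanishes almost everywhere on $\Xi_n$. This contradicts Step 1.
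\end{proof}

Theorem \ref{thm:main} now follows from Propositions \ref{prop:easy} and \ref{prop:integral} and Theorems \ref{thm:smooth} and \ref{thm:unitary}.

\section{Wave front sets and real flag varieties}\label{sec:WF}

Let $G$ be linear. By the theorem of Schmid and Vilonen \cite{SV00}, the Kostant--Sekiguchi correspondence carries the orbits in $\WF(V)$ onto those in $\AV(V)$. Theorem \ref{thm:WF} uses linearity only through this statement, so it also holds under \cite[Hypothesis 1.2]{Ki26}. Condition (6) is unchanged by $X\mapsto-X$, so sign conventions play no role.

\subsection{Criterion by wave front sets}

We compare (4) and (6) through the hyperk\"ahler structure of nilpotent orbits. Put $\lie{u}=\lie{k}\oplus i\lie{p}$, and let $\cN_{\lie{g}}$ be the nilpotent cone of $\lieC{g}$. In the following statement, $\varrho$ is the hyperk\"ahler potential and $\mathbf m$ is the real moment map.

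\begin{fact}[Kronheimer \cite{Kr90}, Swann \cite{Sw91}, Vergne \cite{Ve95}; see \cite{Br98}]\label{fact:HK}
There are maps $\varrho\colon\cN_{\lie{g}}\to[0,\infty)$ and $\mathbf m\colon\cN_{\lie{g}}\to\lie{u}$, vanishing at $0$, with the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item On each non-zero orbit, $\varrho$ is smooth, strictly plurisubharmonic and invariant under $\exp\ad(\lie{u})$. For $\xi\in\lie{u}$, and with a universal sign,
\[
\frac{d}{dt}\Big|_{t=0}\varrho(e^{it\ad\xi}X)=\pm(\mathbf m(X),\xi).
\]
\item The set $\cM$ of $(T_1,T_2,T_3)\in\lie{u}^3$ with $T_2+iT_3\in\cN_{\lie{g}}$ and $T_1=\mathbf m(T_2+iT_3)$ is stable under cyclic permutations.
\item The maps $T\mapsto T_2+iT_3$ and $T\mapsto T_1+iT_2$ are bijections from $\cM^\theta=\cM\cap(\lie{k}\times i\lie{p}\times i\lie{p})$ onto $\cN_{\lie{g}}\cap\lieC{p}$ and $\cN_{\lie{g}}\cap\lie{g}$, respectively. The resulting bijection between these two cones induces the Kostant--Sekiguchi correspondence.
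\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:potential}
One has $|\mathbf m(X)|=|X|/\sqrt2$ and $\varrho(X)\ge c|X|$ for some $c>0$.
\end{lemma}

\begin{proof}
For $T\in\cM$, the elements $T_2+iT_3$ and $T_1+iT_2$ are nilpotent, hence isotropic. So $|T_1|=|T_2|=|T_3|$, which is the first assertion. For $X\ne0$, solve $\dot X_t=[i\xi_t,X_t]$ with $X_0=X$, where $\xi_t$ is the unit vector along $\pm\mathbf m(X_t)$ for which $\varrho$ decreases. Since $\xi_t$ is bounded, the solution exists in the orbit for $0\le t\le1$ and satisfies $|X_t|\ge c'|X|$. Then $\varrho(X)\ge\varrho(X)-\varrho(X_1)=\int_0^1|\mathbf m(X_t)|\,dt\ge c|X|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WF}]
Let $\lie{u}_H,\varrho_H,\mathbf m_H,\cM_H$ be the corresponding objects for $\lie{h}$. For $X\in\cN_{\lie{g}}$ with nilpotent projection, put
\[
f(X)=\varrho(X)+\varrho_H(-\pr X),\qquad \Phi(X)=\pr\mathbf m(X)+\mathbf m_H(-\pr X).
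\]
For $\xi\in\lie{u}_H$, the derivative of $f$ along $e^{it\ad\xi}$ is $\pm(\Phi(X),\xi)$. Call $X\in\cN_{\lie{g}}$ \emph{balanced} if $\pr(X)$ is nilpotent and $\Phi(X)=0$. For $T\in\cM$, the element $T_2+iT_3$ is balanced if and only if $-\pr(T)\in\cM_H$. By Fact \ref{fact:HK} (ii), this holds if and only if $T_1+iT_2$ is balanced. By (iii), $\AV(V)$ contains a non-zero balanced element if and only if $\WF(V)$ does. It remains to show that these two statements are the negations of (4) and (6).

Suppose that (4) fails at $X$. Passing to a closed orbit in $\overline{K_{H,\CC}X}$, we may assume that $K_{H,\CC}X$ is closed and non-zero. By Lemma \ref{lem:potential}, $f$ attains a minimum on this orbit, say at $X$. Then $\Phi(X)$ is orthogonal to $\lie{k}_H$. But $\Phi(X)\in\lie{k}_H$ by (iii), so $X$ is balanced.

If (6) fails, argue in the same way with a closed $H$-orbit in $\overline{\Ad(H)X}$. One exists because the orbits are semialgebraic. At a minimum, $\Phi(X)$ is orthogonal to $i(\lie{h}\cap\lie{p})$, and it lies in this space by (ii) and (iii). So $X$ is again balanced.

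Conversely, let $X\ne0$ be balanced. We claim that $X\notin\cN(\lieC{g},H_\CC)$. Otherwise, the Hilbert--Mumford criterion gives $\xi\in\lie{u}_H$ with $X_t=e^{it\ad\xi}X\to0$ as $t\to\infty$. By (i), the function $f(X_t)$ is strictly convex. Its derivative vanishes at $t=0$, and it tends to $0$ as $t\to\infty$ by Lemma \ref{lem:potential}. This is impossible. Hence a non-zero balanced element of $\AV(V)$ violates (4), and one of $\WF(V)$ violates (6).
\end{proof}

\subsection{Degenerate principal series}

We need two more known results.

\begin{fact}[{\cite[Section 3]{BV80}}; see also \cite{Ba00}]\label{fact:induced}
For any non-zero finite-dimensional representation $F$ of $Q$, the union of the wave front sets of the irreducible subquotients of $\Ind_Q^G(F)$ is $\Ad(G)\lie{q}^\perp$.
\end{fact}

\begin{fact}[{\cite[Theorem A]{KO13}} together with \cite{Be88}]\label{fact:spherical}
Let $H_1\subset H$ be a closed subgroup with finitely many components. If $P_H$ has an open orbit on $H/H_1$, then the representation of $H$ on square-integrable half-densities on $H/H_1$ has finite multiplicities almost everywhere.
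\end{fact}

\begin{proof}[Proof of Corollary \ref{cor:flag}]
By Theorem \ref{thm:WF} and Fact \ref{fact:induced}, the property in question does not depend on $F$. We may thus choose a convenient $F$ for each direction.

Suppose that $P_H$ has an open orbit. The union of its open orbits is the complement of a proper real algebraic subset, so it has full measure and finitely many components. Hence $L^2(G/Q)|_H$ is a finite sum of representations as in Fact \ref{fact:spherical}. Each irreducible summand of the $G$-representation $L^2(G/Q)$ therefore satisfies (5).

Suppose that $P_H$ has no open orbit. As in \cite{KO13}, we use Rosenlicht's theorem to obtain a non-constant real rational function $\varphi$ on $G/Q$ that is invariant under $P_H$. Choose $F$ so that $\Ind_Q^G(F)$ is the space of smooth densities. Integration over the sets $\varphi^{-1}(I)$, with $I$ an interval, gives infinitely many linearly independent continuous $P_H$-invariant functionals. By Frobenius reciprocity, $\Hom_H(\Ind_Q^G(F),C^\infty(H/P_H))$ is infinite dimensional. The source has finite length under $G$, and the target has finite length under $H$. So some irreducible subquotient of $\Ind_Q^G(F)$ violates (1).
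\end{proof}

\end{document}
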